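\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\sA}{\mathsf A}
\newcommand{\sN}{\mathsf N}
\newcommand{\sa}{\mathsf a}

\begin{document}

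\title{STANDING KELVIN WAVES FOR THE 3D EULER EQUATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vibrations of a columnar vortex computed by Kelvin in 1880 turn around the axis and stand along it, so they have no continuous symmetry. The planar Kelvin waves of Burbea and the helical ones of Cao, Fan, Li and Qin depend on such a symmetry. We prove that Kelvin's original waves on the Rankine vortex continue to exact solutions of the Euler equations in $\R^3$. This holds for every azimuthal number $m\ge4$, every small amplitude, and uncountably many axial wavenumbers near any point of the principal branch. The velocity is Lipschitz and the vorticity is confined to a tube. The linearized equations form a transmission problem of mixed elliptic and hyperbolic type with small divisors, which we solve by geometric optics within a Nash--Moser iteration.
\end{abstract}

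\maketitle

\section{Introduction}\label{sec1}

Waves on a vortex core control how concentrated vortices respond to disturbances, in classical fluids and in superfluids. Their study began with Kelvin's paper \cite{Kel}, and their dispersion relation has recently been measured in the laboratory \cite{BFG}. Kelvin's calculation is linear. Here we show that the three-dimensional waves he wrote down are the leading terms of exact solutions. We first recall his result.

\subsection{The 3D Euler equations near the Rankine vortex}
The Euler equations in $\R^3$ read
\begin{equation}\label{euler}
\partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v=-\nabla P,\qquad \nabla\cdot\mathbf v=0 .
\end{equation}
In cylindrical coordinates $(R,\Theta,x_3)$ the Rankine vortex is the steady solution $\mathbf v_0=\min(R,R^{-1})\,\mathbf e_\Theta$. Its vorticity is $2\mathbf e_3$ in the core $R<1$ and zero outside. Kelvin looked for infinitesimal disturbances in which the boundary of the core is
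\begin{equation}\label{kelvin}
R=1+\eps\cos\big(m(\Theta-\Omega t)\big)\cos(kx_3).
\end{equation}
We describe the modes which turn more slowly than the core by $\lambda=(\mu,k)\in(0,\infty)^2$, where $\mu$ is the radial wavenumber, and put
\begin{equation}\label{param}
\tau=\sqrt{1+\mu^2/k^2},\qquad \sigma=\frac2{m\tau},\qquad \Omega=1-\sigma .
\end{equation}
Let $J_n,K_n$ be the usual Bessel functions, $\Lambda_n(x)=-xK_n'(x)/K_n(x)$, $\Lambda_n(0)=n$, and
\begin{equation}\label{dj}
d_j(\lambda)=j\mu J_m'(j\mu)+\Big(\tau m-\frac{\mu^2}{k^2}\Lambda_m(jk)\Big)J_m(j\mu),\qquad j\ge1 .
\end{equation}
Kelvin's dispersion relation is $d_1=0$; see \cite{Kel} or \cite[Chapter 12]{Saf}. It has branches $\mu=\mu_q(k)$, $q=1,2,\dots$ (Lemma \ref{disp}). We write $\Omega_{m,q}(k)$ for the corresponding angular velocities. The \emph{principal branch} $q=1$ is the one which issues at $k=0$ from the planar wave with $\Omega=1-1/m$.

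\subsection{Nonlinear Kelvin waves and flows without symmetry}
For $k=0$, exact waves are due to Burbea \cite{Bur} and Hmidi, Mateu and Verdera \cite{HMV}. Large amplitudes are treated in \cite{HMW,HTZ}. In three dimensions, Cao, Fan, Li and Qin \cite{CFLQ} confirmed a prediction of Lucas and Dritschel \cite{LD} by constructing helical patches which bifurcate from a column without helical swirl. Peralta-Salas and Wan \cite{PW} obtained stationary helical tubes with swirl. In each case a continuous symmetry reduces \eqref{euler} to an elliptic problem in the plane. For the linear modes of smooth columns we refer to Gallay and Smets \cite{GS}.

The wave \eqref{kelvin} is the sum of a left-handed and a right-handed helical wave, and no such reduction is available for it. Being steady in a rotating frame, it also meets the obstructions to non-symmetric equilibria pointed out by Grad \cite{Grad}. Steady flows with nested Bernoulli surfaces and no continuous symmetry were constructed by Lortz \cite{Lor}, and recently by Drivas, Elgindi and Ginsberg \cite{DEG}, G\'omez-Serrano, Liehr and Taylor \cite{GLT}, Landreman \cite{Lan}, and Nilsson, Wahl\'en and Weber \cite{NWW}, where more references can be found. In these works the rotational flow ends at the boundary of the fluid. For a vortex in $\R^3$ it must instead be joined, with no jump in the velocity, to a potential flow which approaches $\mathbf v_0$ at infinity. We know of no earlier nonlinear Kelvin wave of permanent form without a continuous symmetry.

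\subsection{Main result and ideas of the proof}
Let $Q_\alpha$ be the rotation about the $x_3$-axis which increases $\Theta$ by $\alpha$.

\begin{definition}
An \emph{$m$-fold standing Kelvin wave} with wavenumber $k$ and angular velocity $\Omega$ is a solution $\mathbf v(\mathbf x,t)=Q_{\Omega t}\mathbf u(Q_{-\Omega t}\mathbf x)$ of \eqref{euler} whose profile $\mathbf u$ is Lipschitz, $2\pi/k$-periodic in $x_3$, and invariant under $Q_{2\pi/m}$ and under the reflection $x_3\mapsto-x_3$.
\end{definition}

\begin{theorem}\label{main}
Let $m\ge4$ and $q\ge1$. Let $I\subset(0,\infty)$ be a nonempty open interval on which $\mu_q(k)<\sqrt3\,k$; if $q=1$, every interval has this property. There is $\eps_0>0$ such that for every $\eps\in(0,\eps_0)$ uncountably many $k\in I$ carry an $m$-fold standing Kelvin wave with the following properties.
\begin{enumerate}
\item The support of $\nabla\times\mathbf u$ is the tube
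\[
D=\{R\le 1+\eps\cos(m\Theta)\cos(kx_3)+\zeta(\Theta,x_3)\},
\]
where $\|\zeta\|_{C^s}\le C_s\eps^{3/2}$ for all $s$. Moreover $|\Omega-\Omega_{m,q}(k)|\le C\eps^{1/2}$.
\item $\|\mathbf u-\mathbf v_0\|_{W^{1,\infty}(\R^3)}\le C\eps$, and $\mathbf u-\mathbf v_0=O(R^{-m-1})$ as $R\to\infty$. The field $\mathbf u$ is $C^2$ in $D$. Away from the axis it is $C^\infty$ up to $\partial D$ from either side.
\item In the rotating frame, all streamlines in $D$ off the axis are closed with period $2\pi/(1-\Omega)$, and they lie on nested Bernoulli surfaces.
\item No nontrivial one-parameter group of rigid motions preserves $\mathbf u$.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $I$ is arbitrary, every point of the principal branch is a limit of exact waves. The same holds on every other branch $\mu_q$ once $k$ is large. The waves are tangent to the planes $x_3\in(\pi/k)\Z$, so they also describe a vortex stretched between two plates.
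\end{remark}

\begin{remark}
The theorem does not cover $m\le3$, because we use the vanishing of the wave on the axis. The condition $\mu<\sqrt3\,k$, that is $\tau<2$, says that only one azimuthal harmonic carries inertial waves. We do not prove that the set of wavenumbers has positive measure.
\end{remark}

We parametrize the core by its closed streamlines. The linearized equations then reduce to one scalar equation, which at the Rankine vortex acts on the harmonic $\sin(lm\Theta)$ in the core as
\[
(1-\tau^2/l^2)^{-1}(\partial_1^2+\partial_2^2)+\partial_3^2 .
\]
It is elliptic for $l\ge2$ and hyperbolic for $l=1$. The rays of the hyperbolic part pass through the axis and are totally reflected by the potential flow outside. The $j$th axial harmonic therefore has a divisor of the form $\cos(j\mu+\mathrm{const})+O(1/j)$. A wave of positive amplitude couples all harmonics at top order, so the inverse is two derivatives short of a perturbation argument.

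We recover these two derivatives by adding two equations to the problem. One makes the return map of the rays conjugate to a prescribed rotation. The other prescribes the mean phase lost in a reflection. When they hold, two terms of geometric optics and a boundary layer give a parametrix with small error (Proposition \ref{linear}). The choice of norm is essential. We use $L^1$ in the radius and $\ell^1$ in the Fourier indices. In this norm the elliptic estimate is optimal, the hyperbolic equation accepts the same sources, and the parametrix can be checked one mode at a time.

Several ingredients are borrowed. Closed streamlines with a reflection symmetry go back to \cite{Lor}. Streamlines of a common period are used in \cite{GLT}, together with a splitting into oscillatory and elliptic parts and a separate treatment of the region $r\lesssim1/j$. Straightening the leading terms before a Nash--Moser iteration is the method of Plotnikov and Toland \cite{PT} for standing water waves. The role of the ray dynamics in linear problems of this type is studied in \cite{DWZ,CL}. We also use Lax's construction \cite{Lax} and Zehnder's approximate inverses \cite{Zeh}.

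\subsection{Notation and organization}
Our reference coordinates are $(r,\theta,z)\in(0,2]\times\T^2$, with $\T=\R/2\pi\Z$. We put $M_\inn=\{r\le1\}$ and $M_\ex=\{1\le r\le2\}$. All functions have period $2\pi/m$ in $\theta$. The $\theta$-mean is $\Pi_0$, and $\Pi=I-\Pi_0$. Vectors are measured in the frame $(\partial_r,r^{-1}\partial_\theta,\partial_z)$ and forms in the dual frame. The divergence refers to $r\,dr\,d\theta\,dz$. We write $\langle l,j\rangle=1+|l|+|j|$.

Let $H$ be the Hilbert space with orthonormal basis $e_l=\sin(lm\theta)$, $l\ge1$, and let $\sN e_l=le_l$. Even functions of mean zero are identified with $H$ by $\cos(lm\theta)\mapsto e_l$, so that $\partial_\theta=\pm m\sN$. Set
\[
\|u\|_{C^s_\alpha}=\max_{a+b+c\le s}\ \sup\ r^{-\alpha}\,|(r\partial_r)^a\partial_z^b\partial_\theta^cu| .
\]
For a function $A(r,z)$ with values in the bounded operators on $H$ we use the same norm, with $\partial_\theta$ replaced by the commutator with $\sN$. Up to a fixed loss of derivatives, it measures the decay of the matrix of $A$ off the diagonal. Multiplication by a smooth function, followed by $\Pi$, is such an operator.

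These are weighted $C^s$ norms in the variable $\log r$; for operators they are the norms of $e^{it\sN}Ae^{-it\sN}$. So the usual tame calculus applies \cite[Part II]{Ham}: products, inverses, Riesz projections, flows, and composition with diffeomorphisms near the identity and with their inverses are smooth tame operations. The letter $d$ denotes a finite loss of derivatives. It may grow from line to line but does not depend on $s$. The size of the perturbation is measured by numbers $\nu_s$ specified below, and $\nu_d$ is always small. We write
\[
u=\cO(r^\alpha)\quad\text{if}\quad \|u\|_{C^s_\alpha}\le C_s\nu_{s+d}\ \text{ for all }s .
\]
Thus $\cO$ always denotes a small quantity. A linear map is \emph{tame} if it is bounded by $C_s(\|f\|_{s+d}+\nu_{s+d}\|f\|_d)$ in the norm of order $s$.

Section \ref{sec2} treats the dispersion relation. Section \ref{sec3} sets up and linearizes the equations. Section \ref{sec4} solves the linear problem, and Section \ref{sec5} proves Theorem \ref{main}. The iteration and the choice of parameters are in the appendices.

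\section{Preliminary: the dispersion relation and the divisors}\label{sec2}

The facts on Bessel functions used below are in \cite[Chapter 10]{DLMF}. For $n\ge2$ we have
\begin{equation}\label{Lam}
\Lambda_n(x)\ge n,\qquad |(x\partial_x)^a\Lambda_n(x)|\le C_a(n+x).
\end{equation}
Indeed, $\Lambda_n(x)$ is the minimum of $\int_1^\infty(u'^2+(n^2r^{-2}+x^2)u^2)\,r\,dr$ under $u(1)=1$, and $r^{-n}e^{-x(r-1)}$ is a test function. The form stays coercive for $|\arg x|\le\pi/8$, so Cauchy's estimate gives the derivatives.

\begin{lemma}\label{disp}
Let $0=\zeta_0<\zeta_1<\cdots$ be the nonnegative zeros of $J_m$. For each $k>0$ the equation $d_1=0$ has exactly one root $\mu_q(k)$ in $(\zeta_{q-1},\zeta_q)$. This root is simple, analytic in $k$ and not constant, and $\mu_1(k)<\sqrt3\,k$. For each $j\ge2$ the function $d_j(\mu_q(k),k)$ has only isolated zeros.
\end{lemma}

\begin{proof}
The product formula for $J_m$ gives
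\[
\frac{d_1}{\mu^2J_m(\mu)}=\frac m{k^2(\tau-1)}-\sum_{i\ge1}\frac2{\zeta_i^2-\mu^2}-\frac{\Lambda_m(k)}{k^2}.
\]
On each interval the right side has negative $\mu$-derivative and runs from $+\infty$ to $-\infty$. On $(0,\zeta_1)$ it is negative where $\tau\ge2$, by \eqref{Lam}.

For fixed $j$, bounded $\mu$ and $k\to\infty$,
\[
d_j/(j\mu)=J_{m-1}(j\mu)-\frac\mu k\big(1+O(k^{-1})\big)J_m(j\mu).
\]
At a zero of $J_{m-1}$ one has $J_{m-1}'=-J_m\ne0$. Taking $j=1$, we find that $\mu_q(k)=\mu_\infty(1-1/k)+O(k^{-2})$, where $\mu_\infty$ is the zero of $J_{m-1}$ in $(\zeta_{q-1},\zeta_q)$. If $d_j$ vanished on the whole branch, the same argument would give $J_{m-1}(j\mu_\infty)=0$ and $j(\mu_q-\mu_\infty)=-\mu_\infty/k+O(k^{-2})$. This forces $j=1$.
\end{proof}

Choose a point of the branch with $k\in I$ and $\mu_q'(k)\neq0$. Around it fix a small closed rectangle $U$ on which $k\in I$, $\tau<2$, $\partial_kd_1\ne0$ and $\mu J_m'(\mu)+\tau mJ_m(\mu)\ne0$. We arrange that $\{d_1=0\}\cap U$ is a graph $k=k_0(\mu)$, with $k_0'\neq0$, which avoids the horizontal sides of $U$. All constants are uniform on $U$.

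Put
\[
\Delta_j=\frac{k^2}{\mu^2}\Big(\frac{\pi\mu}{2j}\Big)^{1/2}d_j,\qquad \vartheta_j=j\mu-\frac{m\pi}2-\frac\pi4,\qquad b^*_\pm=-k\pm\frac{ik^2}\mu .
\]
Hankel's expansions, which may be differentiated, give
\begin{equation}\label{hankel}
\Delta_j=\Delta_j^0+O(1/j),\qquad \nabla_\lambda(\Delta_j-\Delta_j^0)=O(1),\qquad \Delta_j^0:=\operatorname{Re}\big(b_+^*e^{i\vartheta_j}\big).
\end{equation}
The set of non-resonant parameters is
\begin{equation}\label{dio}
\cD=\big\{\lambda\in U:\ |\sin j\mu|\ge\gamma/j\ \ (j\ge1),\quad |\Delta_j(\lambda)|\ge\gamma/j\ \ (j\ge2)\big\}.
\end{equation}

\begin{lemma}\label{cantor}
There is $\gamma>0$ such that every graph $k=k(\mu)$ sufficiently close to $k_0$ in the Lipschitz norm contains uncountably many points of $\cD$.
\end{lemma}

The proof is in Appendix \ref{apb}. We fix this $\gamma$.

\section{The equations for standing Kelvin waves}\label{sec3}

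\subsection{Reformulation and functional setting}
Fix a reference value $\lambda_*=(\mu_*,k_*)\in U$. The unknown is
\[
x=(\eta,\varphi_\inn,\varphi_\ex,c,h,\lambda-\lambda_*)\in C^s_{5/2}(M_\inn)^3\times C^s_{7/2}(M_\inn)\times C^s(M_\ex)\times\R\times C^s(\T)\times\R^2 .
\]
Its norm is $\|x\|_s$, and in Sections \ref{sec3} and \ref{sec5} we take $\nu_s=\|x\|_s$. The functions $\eta_2,\varphi_\inn,\varphi_\ex$ are odd in $\theta$, and $\eta_1,\eta_3$ are even. The functions $\eta_3,h$ are odd in $z$, and the others are even. The function $h$ first appears in Section \ref{sec5}.

Extend $\eta$ across $r=1$ by a fixed Seeley extension in $r$, with support in $r<3/2$. Define
\[
Y(r,\theta,z)=(R,\Theta,Z)=(r+\eta_1,\ \theta+\eta_2/r,\ z+\eta_3),\qquad Z=kx_3 .
\]
Let $g=Y^*(dR^2+R^2d\Theta^2+k^{-2}dZ^2)$ and $K=Y^*\partial_\Theta$. Define $\rho$ by $Y^*(R\,dR\,d\Theta\,dZ)=\rho\,r\,dr\,d\theta\,dz$. With $\sigma,\Omega$ from \eqref{param}, the velocity one-form on the two sides is to be
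\[
v_\inn=g(\sigma\partial_\theta+\Omega K),\qquad v_\ex=d\theta+d\varphi_\ex .
\]
By parity, $\Pi_0v_\inn=B(r,z)\,d\theta$, and $B=r^2+\cO(r^{7/2})$. Let $\Lambda$ multiply $e_le^{ijz}$ by $\frac12\Lambda_{lm}(2k|j|)$. We define $E=(E_1,\dots,E_7)$ by
\begin{equation}\label{E}
\begin{aligned}
&E_1=\Pi v_\inn-d\varphi_\inn,\qquad E_2=\Pi\rho &&\text{in }M_\inn,\\
&E_3=\divv(\rho g^{-1}v_\ex)&&\text{in }M_\ex,\\
&E_4=B-1,\quad E_5=\varphi_\ex-\varphi_\inn,\quad E_6=\rho\,(g^{-1}v_\ex-\Omega K)^r&&\text{on }r=1,\\
&E_7=(\partial_r+\Lambda)\varphi_\ex-c\,e_1\cos z&&\text{on }r=2 .
\end{aligned}
\end{equation}
We measure $E_1$ in $C^s_{5/2}$, $E_2$ in $C^s_{3/2}$ and the other components in $C^s$. The target space consists of the data which have the parities of $E$ and whose first two components have zero $\theta$-mean. In the frames above $DY=I+\cO(r^{3/2})$, so $E$ is a smooth tame map. It vanishes when $(\eta,\varphi_\inn,\varphi_\ex,c)=0$, whatever $\lambda$ is. The number $c$ is the strength of an auxiliary external potential flow, which will be removed at the end.

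\begin{lemma}\label{zeros}
If $x$ is small and smooth, $E(x)=0$ and $c=0$, then $Y_*v_\inn$ and $Y_*v_\ex$ define a standing Kelvin wave. It has properties (2) and (3) of Theorem \ref{main}, with $\|x\|_d$ in place of $\eps$.
\end{lemma}

\begin{proof}
In Cartesian coordinates $Y$ and $\partial_\theta Y$ are $C^2$ across the axis, and $Y$ is a diffeomorphism near the identity. By $E_3=E_7=0$, the potential $\varphi_\ex$ continues harmonically to $R>2$ as a series in $R^{-lm}$ and $K_{lm}(k|j|R)$. On $r=1$ we have, for every $x$,
\begin{equation}\label{jump}
(v_\ex-v_\inn)_{\rm tan}=(dE_5-E_4\,d\theta-E_1)_{\rm tan},\qquad \rho\big(g^{-1}(v_\ex-v_\inn)\big)^r=E_6 .
\end{equation}
Hence the velocity $\mathbf u$ is continuous. It is divergence free because $E_2=E_3=0$.

In the core $\mathbf u-\Omega\partial_\Theta=\sigma Y_*\partial_\theta$ and $dv_\inn=dB\wedge d\theta$. Extend $B$ by $1$ outside the core. Then $\iota_{\mathbf u-\Omega\partial_\Theta}\,d\mathbf u^\flat=-\sigma\,d(B\circ Y^{-1})$ on $\R^3$. This is \eqref{euler} for the rotating field, with the continuous pressure
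\[
P=\sigma B\circ Y^{-1}+\Omega\,\mathbf u^\flat(\partial_\Theta)-\tfrac12|\mathbf u|^2 .
\]
The Bernoulli surfaces are the level sets of $B$, and $\partial_rB>0$ in $M_\inn$.
\end{proof}

\subsection{Linearization}
For a vector field $w$ on $M_\inn$ with zero $\theta$-mean, put
\[
\mathcal Nw=\Pi(gw)+\sigma^{-1}\iota_{\partial_\theta^{-1}w}(dB\wedge d\theta).
\]
For $\eta=0$, on fields with components $(W_1\sin lm\theta,W_2\cos lm\theta,W_3\sin lm\theta)$, this is the matrix
\[
\begin{pmatrix}1&-\tau/l&0\\-\tau/l&1&0\\0&0&k^{-2}\end{pmatrix}.
\]
It is invertible uniformly in $l$ since $1<\tau<2$. In general $\mathcal N$ differs from it by $\cO(r^{3/2})$. Let $\rho_0=\Pi_0\rho$, and define
\[
A=\rho_0\,\mathcal N^{-1}\ \text{ in }M_\inn,\qquad A=\rho g^{-1}\ \text{ in }M_\ex,\qquad A=0\ \text{ for }r>2 .
\]
A dot denotes a variation. We write $\equiv$ for equality modulo terms which are bilinear in $E(x)$ and the variation, with smooth tame coefficients.

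\begin{lemma}\label{lin}
Keep $\lambda$ fixed. Define $\xi$ by $\dot Y=DY\,\xi$. Put $w=\sigma\partial_\theta\xi$, and $p=\dot\varphi-v(\xi)$ on each side. Then
\begin{gather*}
\dot E_1\equiv\mathcal Nw-dp,\qquad \sigma\partial_\theta\dot E_2\equiv\divv(\rho_0w),\qquad \dot E_3\equiv\divv(A\,dp),\\
\dot E_4\equiv dB(\Pi_0\xi)+\Pi_0\,g(w,\partial_\theta),\qquad \dot E_5\equiv p_\ex-p_\inn,\\
\dot E_6\equiv(A\,dp_\ex)^r-\rho_0w^r,\qquad \dot E_7=(\partial_r+\Lambda)p-\dot c\,e_1\cos z .
\end{gather*}
\end{lemma}

\begin{proof}
The variations of $g$ and $K$ are their Lie derivatives along $\xi$, and $\dot\rho=\divv(\rho\xi)$. Since $dv_\inn=dB\wedge d\theta+dE_1$,
\[
\dot v_\inn=\mathcal L_\xi v_\inn+gw=\iota_\xi(dB\wedge d\theta)+\iota_\xi dE_1+d(v_\inn(\xi))+gw .
\]
The function $v_\inn(\xi)$ is odd in $\theta$. Applying $\Pi$ and $\Pi_0$ gives $\dot E_1$ and $\dot E_4$. Also $\dot E_2\equiv\divv(\rho_0\Pi\xi)$. The formula for $\dot E_5$ follows from \eqref{jump}.

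Outside, $\dot v_\ex=\mathcal L_\xi v_\ex+dp$. The vector density $X=\rho(g^{-1}v_\ex-\Omega K)$ has divergence $E_3$, and therefore
\[
\dot X=\operatorname{curl}(X\times\xi)+E_3\,\xi+A\,dp .
\]
This gives $\dot E_3$. The radial component of the curl involves only tangential derivatives. On $r=1$ we have $X\equiv\rho_0\sigma\partial_\theta$ by \eqref{jump}, so that component is $\equiv-\rho_0w^r$. Finally, $\xi=0$ near $r=2$.
\end{proof}

Eliminating $w$ leaves a transmission problem for the odd function $p$. With $y=r^{1/2}p$, its operator is
\begin{equation}\label{P0}
\cP^\circ y=r^{1/2}\divv\big(A\,d(r^{-1/2}y)\big)-\delta_2\Lambda y .
\end{equation}
Here $y$ is continuous, $\delta_1$ and $\delta_2$ denote the Dirac masses at $r=1$ and $r=2$, and derivatives are taken in the sense of distributions on $r>0$. The atom of $\cP^\circ y$ at $r=1$ is the jump of the flux $(A\,dp)^r$. The atom at $r=2$ is $-\sqrt2(\partial_r+\Lambda)p$.

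Put
\[
a_l=(1-\tau^2/l^2)^{-1},\qquad a=a_1=-k^2/\mu^2,\qquad c_m=m^2-\tfrac14 .
\]
For $\eta=0$ the interior flux of $p(r)e_le^{ijz}$ is $a_l(p'+\tau mp/r)$. On this mode $\cP^\circ$ acts as
\begin{equation}\label{Plj}
\cP_{lj}y=(\sa y')'-\Big(\sa\,\frac{l^2m^2-1/4}{r^2}+k^2j^21_{r<2}\Big)y-\varrho_1y\,\delta_1-\varrho_2y\,\delta_2 ,
\end{equation}
where $\sa=a_l,1,0$ on $(0,1)$, $(1,2)$, $(2,\infty)$, and
\[
\varrho_1=a_l(\tau m-\tfrac12)+\tfrac12,\qquad \varrho_2=\tfrac12\Lambda_{lm}(2k|j|)-\tfrac14 .
\]

\section{The linear problem}\label{sec4}

In this section $\lambda=\lambda_*$. We write $\cP^*$ for the operator \eqref{Plj} and mark its coefficients by a star.

\subsection{Setting and statement}
Let $(\nabla_r,\nabla_z,\nabla_\theta)=(\partial_r,\partial_z,r^{-1}\sN)$. We consider operators
\[
\cP=\sum_{\alpha,\alpha'\in\{r,z,\theta\}}\nabla_\alpha\,\sA_{\alpha\alpha'}\nabla_{\alpha'}-\delta_2\mathsf L
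\]
on $H$-valued functions of $(r,z)$. The operator \eqref{P0} has this form, since $r^{-1}=\sN^{-1}\nabla_\theta$. We make three assumptions.
\begin{itemize}
\item[(P1)] The $\sA_{\alpha\alpha'}(r,z)$ are real operators on $H$, zero for $r>2$, and $\sA-\sA^*=\cO(1)$ on $M_\inn$ and on $M_\ex$. They are odd in $z$ if exactly one index is $z$, and even otherwise. The Fourier multiplier $\mathsf L$ is real and even in $j$, and $|\mathsf L_{lj}-\mathsf L^*_{lj}|\le\nu_0\langle l,j\rangle$.
\item[(P2)] In $r<1$, for scalar $u(r,z)$,
\[
\cP(ue_1)=a\big(\partial_r^2-\mu^2\partial_z^2-c_mr^{-2}\big)u\;e_1+\sum_{|\alpha|\le2}\cO(r^{|\alpha|-1/2})\,\partial_{r,z}^\alpha u .
\]
\item[(P3)] In $r\le1$ the operators $P_\pm=\mu^2\sA_{rr}\pm\mu(\sA_{rz}+\sA_{zr})+\sA_{zz}$ have a kernel.
\end{itemize}
Here $\nu_s$ is the sum of the norms of order $s$ of the perturbations in (P1) and (P2).

Let $\kappa=\kappa_{lj}(r)=lm/r+|j|$. A \emph{source} in the mode $(l,j)$ is a pair $(F,G)$ with $F\in L^1(0,2)\oplus\mathbb C\delta_1\oplus\mathbb C\delta_2$ and $\kappa G\in L^1(0,2)$. It represents the distribution $(F+G')e_le^{ijz}$. Its norm is the mass $\|F\|$ plus $\int\kappa|G|$. Let $\mathcal Y_s$ be the space of families of sources with
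\[
\|f\|_s=\sum_{l\ge1,\ j\in\Z}\langle l,j\rangle^s\|f_{lj}\|<\infty .
\]

\begin{proposition}\label{linear}
Assume (P1)--(P3) and $\lambda_*\in\cD$, and let $\beta(\cP)$ be the real number defined in \eqref{beta}. On real sources which are even in $z$ there is a linear map $f\mapsto(y,t,\mathsf r)$, with $y$ and $\mathsf r$ real and even in $z$ and $t\in\R$, such that
\[
\cP y=f+t\,\delta_2e_1\cos z+\beta(\cP)\,\delta_1e_1\mathsf r(z),
\]
\[
\sum\langle l,j\rangle^s\big(\|y_{lj}/r\|_{L^\infty}+\|y_{lj}'\|_{L^1}\big)+|t|+\|\mathsf r\|_{C^s}\le C_s\big(\|f\|_{s+d}+\nu_{s+d}\|f\|_d\big).
\]
For Lipschitz families over $\lambda_*\in\cD$ the same estimate holds in the Lipschitz norms.
\end{proposition}

We write $\cE_{lj}(\delta)$ for any source $f$ with
\begin{equation}\label{err}
\sum_{l',j'}\langle l'-l,j'-j\rangle^s\|f_{l'j'}\|\le C_s\,\nu_{s+d}\,\delta\qquad\text{for all }s .
\end{equation}
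Cutting the coefficients at $r=1$ splits $\cP=\cP_\inn+\cP_\ex$, and each part acts on functions given on its own side. For an interval $J$ put
\[
[y]_J=\sup_J\kappa|y|+\int_J\kappa(|y'|+\kappa|y|),\qquad N(y)=\sup_{(0,1)}(|y'|+\kappa|y|).
\]
We have $\kappa_{l'j'}\lesssim\langle l'-l,j'-j\rangle\kappa_{lj}$. The matrix entries of $\sA-\sA^*$ in the basis $e_le^{ijz}$ decay rapidly off the diagonal, uniformly in $r$. Hence
\begin{equation}\label{pert}
(\cP-\cP^*)(ye_le^{ijz})=\cE_{lj}([y]_{(0,2)}),\qquad (\cP_\ex-\cP_\ex^*)(ye_le^{ijz})=\cE_{lj}([y]_{(1,2)}).
\end{equation}
For the same reason, $e^{ijz}G_0+\sum\nabla_\alpha(e^{ijz}G_\alpha)$ is $\cE_{1j}(\delta)$ whenever $G_0$ and $\kappa_{1j}G_\alpha$ are bounded by $C_s\nu_{s+d}\delta$ in $L^1_rC^s_{\theta,z}$.

\subsection{The unperturbed operator}

\begin{lemma}\label{flat}
Let $(F,G)$ be a source of norm one in the mode $(l,j)$. The following objects can be chosen linearly in $(F,G)$, with bounds independent of $(l,j)$.
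\begin{enumerate}
\item There is $y_0$ with $[y_0]_{(0,2)}\lesssim1$ such that $F+G'-\cP_{lj}y_0$ is a source of bounded norm with no $G$-part. If $l\ge2$, one can achieve $\cP_{lj}y_0=F+G'$.
\item If $l=1$ and $G=0$, there are $y,t$ with
\[
\cP_{1j}y=F-t\delta_1,\qquad N(y)+[y]_{(1,2)}+|t|\lesssim1 .
\]
For $j=\pm1$ one can replace $\delta_1$ by $\delta_2$. For the other $|j|<8$ one can take $t=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Solve $y_0'+\kappa y_0=G/\sa$ from $r=0$. Since $\kappa$ decreases, $(\kappa|y_0|)'+\kappa^2|y_0|\lesssim\kappa|G|$, so $[y_0]_{(0,2)}\lesssim1$. Now $G'-(\sa y_0')'=(\sa\kappa y_0)'$ is a measure of bounded mass, because $|\kappa'|\le\kappa^2$. So are the other terms of $\cP_{lj}y_0$. We may therefore assume $G=0$.

For $l\ge2$ we have $1\le a_l\le C$ and $\varrho_1,\varrho_2>0$, so the problem is coercive. By density let $F$ be real and vanish near $0$. Multiplying the equation by $\operatorname{sgn}y$ gives $\int\kappa^2|y|\lesssim\|F\|$, and then $\int|y''|\lesssim\|F\|$ on each side. Divide each side into intervals $J$ of length comparable to $1/\kappa$, and sum the inequality
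\[
\sup_J(|y'|+\kappa|y|)\lesssim\int_J(|y''|+\kappa^2|y|).
\]
This proves (1). For every $l$, the same argument solves the problem on $(1,2]$ with $y(1)$ prescribed, and gives $[y]_{(1,2)}+\sup|y'|\lesssim\|F\|+\kappa(1)|y(1)|$.

For $l=1$ the equation in $(0,1)$ is $y''+(j^2\mu^2-c_mr^{-2})y=F/a$. For $j\neq0$ we solve it with the kernel $\frac\pi2\sqrt{rr'}J_m(|j|\mu r_<)Y_m(|j|\mu r_>)$, where $r_<$ and $r_>$ are the smaller and the larger of $r,r'$. The bounds
\[
|\sqrt xJ_m(x)|\lesssim\min(x^{m+1/2},1),\qquad |\sqrt xY_m(x)|\lesssim\max(x^{-m+1/2},1),
\]
and those for the derivatives, give $N(y)\lesssim\|F\|$. For $j=0$ we use $r^{1/2\pm m}$ instead. Continue $y$ by the exterior Dirichlet problem. What remains is an atom at $r=1$ of bounded size.

For $j\ge1$ let $y^j$ be the continuous function equal to $(\pi\mu r/2j)^{1/2}J_m(j\mu r)$ inside and to a multiple of $\sqrt rK_m(jkr)$ outside. By \eqref{dj},
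\begin{equation}\label{hom}
\cP_{1j}y^j=\Delta_j\delta_1,\qquad N(y^j)+[y^j]_{(1,2)}\lesssim1 .
\end{equation}
This removes the atom for $2\le|j|<8$. For $j=0$ the function $r^{1/2}\min(r,r^{-1})^m$ produces the atom $m(2-\tau)/(\tau-1)\neq0$ and serves the same purpose. For $j=\pm1$ we continue the interior solution up to $r=2$ as an initial value problem.
\end{proof}

\subsection{Inertial waves in the core}
Put $\mathsf e_\pm=e^{ij(z\pm\mu r)}$. In $r<1$,
\[
\mathsf e_\pm^{-1}\,\cP\,\mathsf e_\pm=(ij)^2P_\pm+ij\,Q_\pm+\cP ,
\]
where $Q_\pm$ has order one and does not depend on $j$. The operators $Q_\pm$ and $\cP$ lower the weight at $r=0$ by one and two. By (P2),
\begin{equation}\label{e1}
P_\pm e_1=\cO(r^{3/2}),\qquad Q_\pm e_1=\cO(r^{1/2}),\qquad \cP e_1=-ac_mr^{-2}e_1+\cO(r^{-1/2}).
\end{equation}
The eigenvalues $a_l\mu^2+k^2$ of $P_\pm^*$ are $0$ for $l=1$ and at least $k^2$ for $l\geq2$. So, by (P3), zero is a simple isolated eigenvalue of $P_\pm$. Let $\phi_\pm$ and $\phi_\pm'$ be right and left null vectors with $e_1$-component $1$. By \eqref{e1}, $\phi_\pm=e_1+\cO(r^{3/2})$, and hence $Q_\pm\phi_\pm=\cO(r^{1/2})$.

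For a scalar function $\alpha$,
\[
(Q_\pm(\alpha\phi_\pm),\phi_\pm')_H=V_r\partial_r\alpha+V_z\partial_z\alpha+\cO(r^{1/2})\alpha .
\]
Here $V$ is the gradient of the quadratic symbol at $(\pm\mu,1)$, paired with the two null vectors. Euler's identity and (P3) give $V_z=\mp\mu V_r$, and $V_r$ is close to $\pm2a\mu$. Setting the expression to zero gives $(\partial_r\mp\mu\partial_z)\alpha=\cO(r^{1/2})\alpha$. We integrate this from $\alpha=1$ on the axis and put $\psi_\pm=\alpha\phi_\pm$. Then $Q_\pm\psi_\pm$ lies in the range of $P_\pm$, and we obtain $\psi^1_\pm\perp e_1$ with
\begin{equation}\label{wkb}
P_\pm\psi_\pm=0,\quad P_\pm\psi_\pm^1+Q_\pm\psi_\pm=0,\quad \psi_\pm=e_1+\cO(r^{3/2}),\quad \psi_\pm^1=\cO(r^{1/2}).
\end{equation}

Let $j\ge4$. Let $\chi_0$ be smooth, with $\chi_0=0$ on $[0,1]$ and $\chi_0=1$ on $[2,\infty)$. For a function $y$ on $(0,1]$ define
\[
\Psi_\pm=e_1+\chi_0(jr)\Big(\psi_\pm-e_1+\frac{\psi^1_\pm}{ij}\Big),\qquad y_\pm=\frac12\Big(y\pm\frac{y'}{ij\mu}\Big),\qquad Ty=e^{ijz}\sum_\pm y_\pm\Psi_\pm .
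\]

\begin{lemma}\label{core}
If $\cP_{1j}y=F\in L^1$ on $(0,1)$ and $N=N(y)<\infty$, then
\begin{align*}
\cP_\inn Ty-\cP^*_\inn(ye_1e^{ijz})={}&-\delta_1e^{ijz}\sum_\pm ij\,y_\pm(1)\big[(\pm\mu\sA_{rr}+\sA_{rz})\psi_\pm\mp\mu ae_1\big]\\
&+\cE_{1j}\big(\|F\|+N/j\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathsf g=y''+j^2\mu^2y=F/a+c_my/r^2$ and $\hat y_\pm=e^{\mp ij\mu r}y_\pm$. Then $\hat y_\pm'=\pm e^{\mp ij\mu r}\mathsf g/(2ij\mu)$. Since $|y|+|y_\pm|\lesssim N/j$,
\begin{equation}\label{gint}
\int_0^1\big(r^{3/2}|\mathsf g|+r^{-1/2}|y_\pm|\big)\,dr\lesssim\|F\|+N/j .
\end{equation}
We have $Ty=\sum\hat y_\pm\mathsf e_\pm\Psi_\pm$. The Leibniz rule gives
\begin{align*}
\cP_\inn Ty={}&\sum_\pm\hat y_\pm\cP(\mathsf e_\pm\Psi_\pm)+\sum_\pm\hat y_\pm'\big(\sA\nabla(\mathsf e_\pm\Psi_\pm)\big)_r\\
&+\sum_\alpha\nabla_\alpha\Big(1_{r<1}\sA_{\alpha r}\,e^{ijz}\frac{\mathsf g}{2ij\mu}(\Psi_+-\Psi_-)\Big)-\delta_1\sum_\pm\hat y_\pm\big(\sA\nabla(\mathsf e_\pm\Psi_\pm)\big)_r ,
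\end{align*}
where the first line is a function on $r<1$.

Uniformly in $j$, the difference $\Psi_\pm-e_1$ is $\cO(r^{3/2})$ and is supported where $1/r\le j$. We claim that, also uniformly in $j$,
\[
\mathsf e_\pm^{-1}\cP(\mathsf e_\pm\Psi_\pm)=-ac_mr^{-2}e_1+\cO(r^{-1/2}).
\]
For $r\ge2/j$, the left side equals $\cP\psi_\pm+Q_\pm\psi_\pm^1+\cP\psi_\pm^1/(ij)$ by \eqref{wkb}, and the claim follows. For $r\le2/j$ it follows from \eqref{e1} and $j^2r^{3/2}+jr^{1/2}\lesssim r^{-1/2}$.

In the second sum, $e_1$ contributes exactly $e^{ijz}\mathsf g\,\sA_{rr}e_1$. By (P2) the whole sum is $e^{ijz}\mathsf g\,(ae_1+\cO(r^{3/2}))$. The main terms of the first two sums add up to $Fe_1e^{ijz}$. Their errors and the third sum are controlled by \eqref{gint}. In the atom, the terms in which $\nabla$ falls on $\mathsf e_\pm$ and multiplies $\psi_\pm$ give the displayed expression. The other terms differ from their unperturbed values by $\cE_{1j}(N/j)$.
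\end{proof}

\subsection{Reflection at the boundary of the core}
Freeze the coefficients at $(1\pm0,z)$ and put $t=j(r-1)$. The leading equation for $e^{ijz}W(t)$ is
\begin{equation}\label{frozen}
\Phi=\sA_{rr}W'+i\sA_{rz}W,\qquad \Phi'+i\sA_{zr}W'-\sA_{zz}W=0 .
\end{equation}
On each half-line this is an equation for $(W,\Phi)\in H^2$ with a bounded generator. For $\cP^*$, the exterior generator has eigenvalues $\pm k$. The interior one has eigenvalues $\pm i\mu$ for $l=1$ and $\pm k/\sqrt{a_l}$ for $l\ge2$. The Cauchy data of decaying solutions are spanned by $(1,-k)e_l$, $l\ge1$, outside and by $(1,k\sqrt{a_l})e_l$, $l\ge2$, inside. These two closed subspaces and the line through $(0,e_1)$ have direct sum $H^2$.

Because of the spectral gaps, Riesz projections continue this decomposition to $\cP$. Apply it to the Cauchy data of $\psi_\pm(1,z)e^{\pm i\mu t}$, which solves \eqref{frozen} inside. We obtain unique scalars $b_\pm(z)$ and solutions $W_\pm(t,z)$ in the decaying subspaces on both half-lines such that
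\begin{equation}\label{refl}
1_{t<0}\,\psi_\pm(1,z)e^{\pm i\mu t}+W_\pm\quad\text{is continuous at }0,\text{ with flux jump }b_\pm(z)e_1 .
\end{equation}
For $\cP^*$ one finds $W^*_\pm=1_{t>0}e^{-kt}e_1$ and $b_\pm=-k\mp ia\mu=b_\pm^*$. In general $b_\pm-b_\pm^*=\cO(1)$. The derivatives of order $s$ of $W_\pm-W^*_\pm$ are bounded by $C_s\nu_{s+d}e^{-c|t|}$, by the Dunford integral.

The symmetry in (P1) and uniqueness give $b_-(z)=\overline{b_+(-z)}$. We define the \emph{mean phase defect}
\begin{equation}\label{beta}
\beta(\cP)=\frac1{2\pi}\operatorname{Im}\int_\T\ell(z)\,dz,\qquad \ell=\log(b_+/b_+^*).
\end{equation}
Its construction involves no small divisor. It is a smooth function of $\lambda_*\in U$ and of the coefficients in (P1) and (P2).

We shall close jumps at $r=1$ as follows. If a function has the jump $e^{ijz}\mathsf d(z)$ with $j\mathsf d/\delta=\cO(1)$, we subtract $1_{r>1}e^{-j(r-1)}e^{ijz}\mathsf d$. This changes its image under $\cP_\ex$ by $\cE_{1j}(\delta)$.

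\begin{lemma}\label{quasi}
For $j\ge4$ there is a continuous $u_j$ with
\[
\cP u_j=\delta_1e_1e^{ijz}\Big(\Delta_j-\Delta_j^0+\frac12\sum_\pm b_\pm(z)e^{\pm i\vartheta_j}\Big)+\cE_{1j}(1/j).
\]
\end{lemma}

\begin{proof}
Let $y=y^j$ as in \eqref{hom}. Then $jy_\pm(1)=\frac12e^{\pm i\vartheta_j}+O(1/j)$. Take $Ty$ inside and $ye_1e^{ijz}$ outside, and add the layer
\[
e^{ijz}\sum_\pm y_\pm(1)\,(W_\pm-W^*_\pm)(j(r-1),z),
\]
cut off smoothly so that it vanishes for $r\le1/2$. By \eqref{refl}, the only jump comes from the terms $\psi^1_\pm y_\pm/(ij)$. Closing it costs $\cE_{1j}(1/j)$. This defines $u_j$.

We compare $\cP u_j$ with $\cP^*(ye_1e^{ijz})=\Delta_j\delta_1e_1e^{ijz}$. The part $Ty$ is covered by Lemma \ref{core}. The exterior estimate in Lemma \ref{flat} gives $[y-y(1)e^{-jk(r-1)}]_{(1,2)}\lesssim1/j$. By \eqref{pert}, we may therefore replace the exterior part $ye_1$ by $\sum y_\pm(1)W_\pm^*$ in the comparison.

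It remains to apply $\cP$ to $j^{-1}e^{ijz}W(j(r-1),z)$, where $W$ is a decaying solution of \eqref{frozen}. The frozen part gives only the jump of $\Phi$. The rest has the form $e^{ijz}G_0+\sum\nabla_\alpha(e^{ijz}G_\alpha)$ with
\[
|G_0|+j|G_\alpha|\lesssim e^{-cj|r-1|},
\]
and likewise for tangential derivatives, because $\sA(r,z)-\sA(1\pm0,z)=O(|t|/j)$. So it has norm $O(1/j)$. The cutoff and the boundary $r=2$ give exponentially small terms. All these remainders are bilinear in the coefficients and $W$. Their values for $(\cP,W_\pm)$ and $(\cP^*,W_\pm^*)$ thus differ by $\cE_{1j}(1/j)$.

By \eqref{refl}, the atoms in the comparison add up to $\sum jy_\pm(1)(b_\pm-b_\pm^*)\delta_1e_1e^{ijz}$. The lemma follows.
\end{proof}

The next step removes the dependence of $b_\pm$ on $z$.

\begin{lemma}\label{atom}
For $j\ge8$ there is a continuous $v_j$ with
\[
\cP v_j=\delta_1e_1e^{ijz}\big(1+\beta\,\mathsf r_j(z)\big)+\cE_{1j}(1),\qquad \|\mathsf r_j\|_{C^s}\le C_sj(1+\nu_{s+d}).
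\]
\end{lemma}

\begin{proof}
The right side of
\[
\mathsf u(z+\mu)-\mathsf u(z-\mu)=\overline{\ell(-z)}-\ell(z)+2i\beta
\]
has mean zero. By the first condition in \eqref{dio}, the solution of mean zero satisfies $\mathsf u=\cO(1)$. Put $\varpi=e^{\mathsf u}=\sum\varpi_ne^{inz}$ and $\tilde\varpi(z)=e^{\ell(z)+\mathsf u(z+\mu)-i\beta}$. Both are $1+\cO(1)$, and
\[
b_\pm(z)\varpi(z\pm\mu)=b_\pm^*e^{\pm i\beta}\tilde\varpi(z).
\]
Define $v_j=\Delta_j^{-1}\sum_{|n|\le j/2}\varpi_nu_{j+n}$. We use Lemma \ref{quasi}, the identity $\vartheta_{j+n}=\vartheta_j+n\mu$, the rapid decay of $\varpi_n$, and \eqref{hankel}. They give
\[
\Delta_j\cP v_j=\delta_1e_1e^{ijz}\Big(\Delta_j-\Delta_j^0+\tilde\varpi\operatorname{Re}\big(b_+^*e^{i(\vartheta_j+\beta)}\big)\Big)+\cE_{1j}(1/j).
\]
The bracket equals $\Delta_j+(\tilde\varpi-1)\Delta_j^0+\beta\Delta_j\mathsf r_j$, where
\[
\mathsf r_j=\Delta_j^{-1}\tilde\varpi\operatorname{Re}\big(b_+^*e^{i\vartheta_j}(e^{i\beta}-1)/\beta\big).
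\]
Now divide by $\Delta_j$. By \eqref{hankel} and \eqref{dio}, $|\Delta_j^0|+1/j\lesssim|\Delta_j|$.
\end{proof}

\subsection{Proof of Proposition \ref{linear}}
We define a parametrix $\mathcal G$ on a source $f$ of norm one in the mode $(l,j)$. Start with $y_0e_le^{ijz}$ from Lemma \ref{flat}(1). If $l\geq2$, nothing is added. If $l=1$, apply Lemma \ref{flat}(2) to the remaining measure, obtaining $y$ and $t$.
\begin{itemize}
\item For $|j|<8$, add $ye_1e^{ijz}$.
\item For $j\ge8$, add $Ty$ inside and $ye_1e^{ijz}$ outside, close the jump, and add $tv_j$.
\item For $j\le-8$, use complex conjugation.
\end{itemize}
In the first case the interior error is controlled by (P2), since $r^{3/2}y''$, $r^{1/2}y'$ and $r^{-1/2}y$ are bounded in $L^1$ and $y'(1-)$ is bounded. With \eqref{pert} and Lemmas \ref{core} and \ref{atom}, we get in all cases
\[
\cP\mathcal Gf=f+\mathcal Kf+\mathcal Bf,\qquad \mathcal Kf=\cE_{lj}(1).
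\]
Here $\mathcal Bf=-t\delta_2e_1e^{ijz}$ for $l=1$, $j=\pm1$, and $\mathcal Bf=\beta t\,\delta_1e_1e^{ijz}\mathsf r_j$ for $l=1$, $|j|\ge8$. Otherwise $\mathcal Bf=0$.

Now sum over the modes. From \eqref{err} and the inequality $(X+X')^s\le2X^s+C_sX'^s$ we obtain
\[
\|\mathcal Kf\|_0\le C\nu_d\|f\|_0,\qquad \|\mathcal Kf\|_s\le C\nu_d\|f\|_s+C_s\nu_{s+d}\|f\|_0,
\]
with $C$ independent of $s$. If $C\nu_d\le\frac12$, then $\|\mathcal K^nf\|_s\le2^{-n}(\|f\|_s+2nC_s\nu_{s+d}\|f\|_0)$. So $I+\mathcal K$ has a tame inverse on every $\mathcal Y_s$. The maps $\mathcal G$ and $\mathcal B$ are tame by construction, the largest factor being $|\Delta_j|^{-1}\lesssim j$. We take for $y$ the real, $z$-even part of $\mathcal G(I+\mathcal K)^{-1}f$.

It remains to check the dependence on $\lambda_*$. The formulas for $\mathcal G,\mathcal K,\mathcal B$ contain smooth tame functions of $\lambda_*$ and of the coefficients. They also contain the solution operators of Lemma \ref{flat}, the functions $y^j$ and $e^{ij\mu r}$, and the numbers $1/\sin n\mu$ and $1/\Delta_j$. A difference quotient over $\cD$ of any of these costs a fixed power of the Fourier indices. For the coercive problems this follows from the resolvent identity, for the Bessel kernels by differentiation, and for the divisors from \eqref{hankel} and \eqref{dio}. Hence the difference quotients of $\mathcal G,\mathcal K,\mathcal B$ are tame. The identity
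\[
(I+\mathcal K)^{-1}-(I+\mathcal K')^{-1}=(I+\mathcal K)^{-1}(\mathcal K'-\mathcal K)(I+\mathcal K')^{-1}
\]
finishes the proof. \qed

\section{Existence of standing Kelvin waves}\label{sec5}

\subsection{Straightening the rays}
We return to the operator $\cP^\circ$ of \eqref{P0} at a small $x$, so $\lambda$ may differ from $\lambda_*$. In $r\le1$ consider its symbol $\mu'^2A_{rr}+\mu'(A_{rz}+A_{zr})+A_{zz}$ for $\mu'$ near $\mu$. It has a simple real eigenvalue $a\mu'^2+k^2+\cO(r^{3/2})$. This eigenvalue vanishes at a unique $\mu'=\mu_+(r,z)=\mu+\cO(r^{3/2})$.

Let $\mathsf h(z)=z+h(z)$, and define $S$ and $\cR$ by
\[
\partial_rS=\mu_+\partial_zS,\qquad S(0,z)=\mathsf h(z),\qquad \cR(z)=\tfrac12\big(S(1,z)+S(1,-z)\big)-\mu_* .
\]
Integration along characteristics gives
\begin{equation}\label{S}
S=\mathsf h(z+\mu r)+\cO(r^{5/2}).
\end{equation}
Let $\chi(r)$ be smooth, zero for $r\le1/2$ and one near $r=1$. Put $\hat S=S-\chi\cR$. Define $\Xi(r,z)=(\tilde r,\tilde z)$ in $r\le1$ by
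\[
\tilde z+\mu_*\tilde r=\hat S(r,z),\qquad \tilde z-\mu_*\tilde r=-\hat S(r,-z).
\]
Then $\tilde r/r-1$ and $\tilde z-z$ are $\cO(1)$, $\tilde r=1$ on $r=1$, and $\Xi$ commutes with $z\mapsto-z$. Extend $\Xi$ continuously to $M_\ex$ with $\tilde r=r$, cutting off $\tilde z(1,z)-z$ so that $\Xi$ is the identity near $r=2$.

Change variables by $\Xi$ in the bilinear form $\int(\cP^\circ y,y')_H\,dr\,dz$, and multiply by the constant $a_*\mu_*/(a\mu)$, where $a_*=a(\lambda_*)$. Call the resulting operator $\tilde\cP$. Let $\omega_\pm$ be the small eigenvalue of its symbol at $(\pm\mu_*,1)$. In $\tilde r<1$ subtract $(\omega_++\omega_-)/2$ from its coefficient $\sA_{zz}$, and $(\omega_+-\omega_-)/(2\mu_*)$ from $\sA_{rz}$. Call the result $\cP(x)$.

\begin{lemma}\label{straight}
The operator $\cP(x)$ satisfies (P1)--(P3) for the parameter $\lambda_*$. Its perturbation terms are smooth tame in $(x,\lambda_*)$ and vanish at $x=0$. The functions $\omega_\pm$ vanish for $r\le1/2$ and are linear combinations of $\cR$ and $\cR'$ with smooth tame coefficients.
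\end{lemma}

\begin{proof}
(P1) follows from $D\Xi=I+\cO(1)$ and \eqref{Lam}. (P3) holds by the choice of $\omega_\pm$. The covector $dS$ is characteristic and $d\hat S-dS=-d(\chi\cR)$. This gives the assertion on $\omega_+$, and $\omega_-$ is its reflection in $z$.

Since $A$ differs from its value at $\eta=0$ by $\cO(r^{3/2})$, the operator $\cP^\circ$ satisfies (P2) with the parameter $\lambda$. The class of remainders in (P2) is preserved by $\Xi$. By \eqref{S}, replacing $\Xi$ near the axis by the map
\[
\tilde z\pm\mu_*\tilde r=\mathsf h(z\pm\mu r)
\]
changes the operator only by such remainders. This map has Jacobian $\mathsf J=(\mu/\mu_*)\mathsf h'(z+\mu r)\mathsf h'(z-\mu r)$, and exactly
\[
\mathsf J^{-1}(\partial_r^2-\mu^2\partial_z^2)=(\mu/\mu_*)(\partial_{\tilde r}^2-\mu_*^2\partial_{\tilde z}^2).
\]
Moreover $\mathsf J$ and $\tilde r/r$ are even in $r$, with values $(\mu/\mu_*)\mathsf h'^2$ and $(\mu/\mu_*)\mathsf h'$ at $r=0$. Therefore $\mathsf J^{-1}r^{-2}=(\mu/\mu_*)\tilde r^{-2}+\cO(1)$. This proves (P2) near the axis. Away from the axis (P2) is contained in (P1).
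\end{proof}

The system we solve is
\[
\cF(x):=\big(E(x),\ \cR(x),\ \beta(\cP(x))\big)=0 .
\]
The map $\cF$ is smooth tame in $(x,\lambda_*)$, and $\cF(0)=0$ for every $\lambda_*\in U$.

\subsection{An approximate right inverse}

\begin{proposition}\label{inverse}
For $\lambda_*\in\cD$ and small $\|x\|_d$ there is a tame linear map $V(x)$ with
\[
\|\cF'(x)V(x)f-f\|_0\le C\|\cF(x)\|_d\|f\|_d .
\]
The estimates also hold for Lipschitz families over $\cD$. If the $E$-component of $f$ is zero, then $V(0)f$ has only $h$- and $\lambda$-components.
\end{proposition}

\begin{proof}
The sign $\equiv$ now also allows terms with a factor $\cR$, one of its derivatives, or $\beta$.

\emph{Step 1: the equation $\dot E\equiv(f_1,\dots,f_7)$ with $\dot\lambda=0$.} By Lemma \ref{lin} we must put $\rho_0w=A(dp+f_1)$ and solve
\begin{gather*}
\divv A(dp+f_1)=\sigma\partial_\theta f_2\ \text{ in }M_\inn,\qquad \divv(A\,dp)=f_3\ \text{ in }M_\ex,\\
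p_\ex-p_\inn=f_5,\qquad (A\,dp_\ex)^r-(A(dp_\inn+f_1))^r=f_6\qquad\text{on }r=1,\\
(\partial_r+\Lambda)p=f_7+\dot c\,e_1\cos z\qquad\text{on }r=2 .
\end{gather*}
After subtracting an exterior extension of $f_5$, this is an equation for $\cP^\circ$. Its source is tamely bounded in $\mathcal Y_s$. We pass to the coordinates $\Xi$ and apply Proposition \ref{linear} to $\cP(x)$. The number $t$ determines $\dot c$. By Lemma \ref{straight}, the equations hold modulo allowed terms, provided that $p$ is tamely bounded in $C^s_{7/2}(M_\inn)\times C^s(M_\ex)$.

To prove this bound, work first in the straightened coordinates and let $\Phi=(\sA\nabla y)_r$. By Proposition \ref{linear}, all tangential derivatives of $\nabla y$ are integrable in $r$. By the equation, so are those of $\partial_r(r\Phi)$ on each side. Hence $y$ and $r\Phi$ are bounded with all their tangential derivatives. As $\sA_{rr}$ is invertible, the equation expresses $r\partial_r(y,r\Phi)$ through tangential derivatives and the source. If $r\Phi$ is counted as one derivative of $y$, each $r\partial_r$ costs one tangential derivative. Thus $p$ is tamely bounded in $C^s_{-1/2}$ on each side.

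Near the axis the original equation holds exactly. If $p\in C^\infty_\alpha$, it gives
\[
\big((r\partial_r)^2+\partial_\theta^2\big)p\in C^\infty_{\min(\alpha+3/2,\,7/2)} .
\]
In $t=\log r$, this operator is inverted on the mode $l$ by the kernel $-e^{-lm|t|}/(2lm)$. The kernel preserves all weights $|\alpha|\le7/2$, because $m\ge4$. After a cutoff in $r$, three such steps take $\alpha$ from $-1/2$ to $7/2$, with a finite loss.

Now put $\Pi\xi=\sigma^{-1}\partial_\theta^{-1}w$, which lies in $C^\infty_{5/2}$. Choose $\Pi_0\xi=\chi(r)\xi_0(z)\partial_r$ so that $\dot E_4\equiv f_4$; this is possible since $\partial_rB$ is close to $2$ on $r=1$. The field $\xi$ determines $\dot\eta$, hence its own extension to $M_\ex$, and then $\dot\varphi=p+v(\xi)$.

\emph{Step 2: the equation for $\cR$.} Vary $h$ alone by $\dot h=\upsilon\circ\mathsf h$, with $\upsilon=\sum_{n\geq1}\upsilon_n\sin nz$. Then $\dot S=\upsilon\circ S$. With $\tilde z=\tilde z(1,z)$ we have $S(1,\pm z)=\mu_*+\cR\pm\tilde z$. Consequently
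\[
\dot\cR\equiv\sum_{n\ge1}\upsilon_n\sin(n\mu_*)\cos(n\tilde z).
\]
By \eqref{dio}, any even function is attained tamely, up to a constant.

\emph{Step 3: the parameters.} Let $f=(f_E,f_\cR,f_\beta)$ and $\dot\lambda$ be given. Apply Step 1 to $f_E-\partial_\lambda E\,\dot\lambda$. Then choose $\dot h$ by Step 2, which does not affect $E$. Two scalar equations remain: the constant in the equation for $\cR$, and the equation for $\beta$. They have the form $\mathsf M(x)\dot\lambda=\mathsf m(x)f$ with $\mathsf m$ tame.

At $x=0$ we have $\partial_\lambda E=0$. For $\eta=h=0$ we have $\cR=\mu-\mu_*$. If also $\mu=\mu_*$, then $\Xi$ is the identity and $b_+$ is a positive multiple of $-k+ik^2/\mu_*$. So $\beta=\arctan(k_*/\mu_*)-\arctan(k/\mu_*)$ there. It follows that
\[
\mathsf M(x)=\begin{pmatrix}1&0\\ *&-\mu_*/(\mu_*^2+k_*^2)\end{pmatrix}+O(\|x\|_d),
\]
which is invertible. This defines $V(x)$.

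Every neglected term is a product of a component of $\cF(x)$, or of its derivatives, and a tame linear function of $f$. This gives the estimate, also in the Lipschitz norms. The last assertion follows from $\partial_\lambda E(0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $\lambda_*\in U$ we first solve the linearized equations $\dot E=0$ at $x=0$, omitting stars. In the core take $p=C_0J_m(\mu r)e_1\cos z$, $w=A\,dp$ and $\xi=\sigma^{-1}\partial_\theta^{-1}w$. By the choice of $U$ we can fix $C_0\neq0$ so that $\xi^r=\cos m\theta\cos z$ on $r=1$. Since $p=O(r^m)$ and $m\ge4$, this variation lies in our spaces.

Continue $p$ harmonically to $M_\ex$ with the same value and flux at $r=1$. The Wronskian with $K_m(kr)$ shows that $\dot E_7=0$ holds with
\[
\dot c=c_1(\lambda_*):=\frac{aC_0K_m(k)}{2K_m(2k)}\,d_1(\lambda_*).
\]
Call this variation $\hat x$, and put $x_1=\hat x-V(0)\cF'(0)\hat x$ for $\lambda_*\in\cD$. By Proposition \ref{inverse}, $x_1$ has the same components $\eta,\varphi_\inn,\varphi_\ex,c$ as $\hat x$, and $\cF'(0)x_1=0$. Hence $\cF(\eps x_1)=O(\eps^2)$.

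Apply Lemma \ref{NM} in the spaces of Lipschitz functions of $\lambda_*\in\cD$. Smoothing operators are given by extension and mollification in $(\log r,\theta,z)$, after dividing by the weight. For small $\eps$ we obtain $x(\lambda_*)$ with
\begin{equation}\label{sol}
\cF(x)=0,\qquad \|x-\eps x_1\|_{s}^{\rm Lip}\le C_s\eps^{3/2}\quad\text{for all }s .
\end{equation}

It remains to make $c$ vanish. By \eqref{sol}, $c/\eps-c_1$ has Lipschitz norm $O(\eps^{1/2})$ on $\cD$. Extend it to $U$ with the same bound. The function $c_1$ vanishes on the graph of $k_0$, and $\partial_kc_1\ne0$ there. By the contraction principle, the extended $c$ vanishes on a graph $k_*=k_\eps(\mu_*)$ with $\|k_\eps-k_0\|_{\rm Lip}\lesssim\eps^{1/2}$. By Lemma \ref{cantor}, this graph contains uncountably many points of $\cD$. At each of them Lemma \ref{zeros} gives a standing Kelvin wave with properties (2) and (3).

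The true parameter is $\lambda=\lambda_*+O(\eps)$ in the Lipschitz norm. Since $k_0'\neq0$, distinct points of the graph give distinct $k\in I$. The distance from $\lambda$ to the branch is $O(\eps^{1/2})$, which gives the bound on $\Omega$. The vorticity is close to $2\mathbf e_3$ in the core and vanishes outside. Writing $Y(\{r=1\})$ as a graph and using \eqref{sol} proves (1).

A one-parameter group which preserves $\mathbf u$ preserves $D$. It therefore preserves the vertical direction and the centroid of the horizontal projection of $D$, which is the origin. So it is generated by some $\alpha\partial_\Theta+\alpha'\partial_Z$. The Fourier coefficients of the boundary at $(m,1)$ and $(m,-1)$ are nonzero. Hence $m\alpha\pm\alpha'=0$, and (4) follows. \qed

\appendix

\section{A Nash--Moser lemma}\label{apa}

This is a version of the theorem in \cite{Zeh}. We include the proof for the sake of the error bound. Consider two scales of Banach spaces with smoothing operators $S_N$ satisfying, for $s'\ge s$,
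\[
\|S_Nx\|_{s'}\le CN^{s'-s}\|x\|_s,\qquad \|x-S_Nx\|_s\le CN^{s-s'}\|x\|_{s'} .
\]
In particular the interpolation inequalities hold.

\begin{lemma}\label{NM}
Suppose that for smooth $x$ with $\|x\|_d$ small, a $C^2$ map $\cF$ and linear maps $V(x)$ satisfy
\begin{gather*}
\|\cF(x)\|_s\le C_s\|x\|_{s+d},\qquad \|V(x)f\|_s\le C_s(\|f\|_{s+d}+\|x\|_{s+d}\|f\|_d),\\
\|\cF'(x)v\|_0\le C\|v\|_d,\qquad \|\cF''(x)[v,v]\|_0\le C\|v\|_d^2,\\
\|\cF'(x)V(x)f-f\|_0\le C\|\cF(x)\|_d\|f\|_d .
\end{gather*}
Let $\|x^0\|_s\le C_s\eps$ for all $s$ and $\|\cF(x^0)\|_0\le C\eps^2$. For small $\eps$ there is a zero $x$ of $\cF$ with $\|x-x^0\|_s\le C_s\eps^{3/2}$ for all $s$.
\end{lemma}

\begin{proof}
Put $\eps_n=\eps^{(3/2)^n}$, $N_n=\eps_n^{-1/(8d)}$, $v^n=V(x^n)\cF(x^n)$ and $x^{n+1}=x^n-S_{N_n}v^n$. Assume that up to step $n$ the norms $\|x^n\|_{2d}$ are small and $\|\cF(x^n)\|_0\le\eps_n^{7/4}$. Then
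\[
\|v^n\|_s\le C_s\|x^n\|_{s+2d},\qquad \|x^{n+1}\|_{s+2d}\le C_s\eps_n^{-1/4}\|x^n\|_{s+2d}.
\]
Since $\prod_{i<n}\eps_i^{-1/4}\le\eps_n^{-1/2}$, the norms of order $s$ of $x^n$, $\cF(x^n)$ and $v^n$ are at most $C_s\eps_n^{-1}$, with $C_s$ independent of $n$ and $\eps$. Interpolation gives $\|\cF(x^n)\|_d\le C\eps_n^{13/8}$, and hence the same bound for $\|v^n\|_0$. Interpolating again, $\|v^n\|_s\le C_s\eps_n^{3/2}$ for every $s$. By Taylor's formula,
\[
\|\cF(x^{n+1})\|_0\le C\big(\|\cF(x^n)\|_d^2+N_n^{-12d}\|v^n\|_{13d}+\|v^n\|_d^2\big)\le C\eps_n^3\le\eps_{n+1}^{7/4}.
\]
The increments are summable in every norm, with sum $O(\eps^{3/2})$. This closes the induction and proves the lemma.
\end{proof}

\section{Non-resonant parameters}\label{apb}

The exponent in \eqref{dio} is too small for a measure estimate. We use nested intervals instead, in the manner of Schmidt \cite{Sch}.

\begin{proof}[Proof of Lemma \ref{cantor}]
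Let $\mathcal C$ consist of the numbers $\mu$ for which the continued fraction of $\mu/\pi$ begins with a fixed block and continues with entries in $\{1,2\}$. Choose the block so that $\mathcal C$ lies inside the $\mu$-range of $U$. On $\mathcal C$ we have $|\sin j\mu|\ge\gamma_1/j$ for some $\gamma_1>0$. In the construction of this Cantor set, the two subintervals of each interval and the gap between them are comparable to that interval. Hence there is $c>0$ with the following property. For $\mu\in\mathcal C$, small $\delta$ and large $L$, the set $\mathcal C\cap[\mu-\delta/2,\mu+\delta/2]$ contains $L^c$ points at mutual distances at least $5\delta/L^2$.

Let $G_j(\mu)=\Delta_j(\mu,k(\mu))$. By \eqref{hankel}, with $\vartheta=\vartheta_j+\arg b_+^*$,
\begin{equation}\label{Gj}
G_j=|b_+^*|\cos\vartheta+O(1/j),\qquad G_j'=-j|b_+^*|\sin\vartheta+O(1)\quad\text{a.e.}
\end{equation}
Fix a large $N_0$, then a large $L$, and put $N_n=N_0L^n$. We construct nested intervals $I_n$, with centre $\mu^n\in\mathcal C$ and radius $N_n^{-2}$, on which $|G_j|\ge\gamma/j$ for $2\le j<N_{n-1}$.

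By Lemma \ref{disp}, we can choose $\mu^1\in\mathcal C$ with $d_j(\mu^1,k_0(\mu^1))\ne0$ for $2\le j<N_0$. Then $I_1$ has the required property if $L$ is large, $\gamma$ is small and $k$ is close to $k_0$.

Given $I_n$, call $j\in[N_{n-1},N_n)$ \emph{bad} if $|G_j|\le1/j$ somewhere on $I_n$. In that case $|G_j|\le C/j$ on all of $I_n$. By \eqref{Gj}, $G_j$ is then monotone on $I_n$, and
\[
|G_j(\mu)|\ge c_0\,j\,|\mu-x_j|\quad\text{on }I_n
\]
for some $x_j\in I_n$. If $j\ne j'$ are bad and lie in $[N,2N)$, then \eqref{Gj} at $\mu^n$ gives $|\sin(j-j')\mu^n|\le C/N$. Hence $|j-j'|\ge\gamma_1N/C$. So there are at most $C\log L$ bad indices, with $C$ independent of $n$ and $L$.

Take $L^c$ separated points of $\mathcal C$ as above, with $\mu=\mu^n$ and $\delta=N_n^{-2}$. For large $L$, at least two of them are at distance at least $2N_{n+1}^{-2}$ from every $x_j$. Either can serve as $\mu^{n+1}$, since for bad $j$ we then have on $I_{n+1}$
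\[
|G_j|\ge c_0jN_{n+1}^{-2}\ge c_0L^{-4}/j .
\]
The two choices give disjoint intervals. With $\gamma\le\min(1,\gamma_1,c_0L^{-4})$, the construction thus yields uncountably many limit points, and each gives a point of $\cD$.
\end{proof}

\end{document}
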